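\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\rz}{{\mathbb R}}
\newcommand{\cz}{{\mathbb C}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{{\mathcal A}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pv}{\operatorname{p.v.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{pr}[1][Proof]{\par\medskip\noindent{\bf #1:}}{\qed\par\medskip}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The best constant in Doob's inequality]
{The best constant in Doob's inequality for non-commutative martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

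\begin{abstract}
Let $2\le p<\infty$. We prove that
\[ \Big\|\sum_n E_n(x_n)\Big\|_p\le\frac{1}{\sin^2\frac{\pi}{2p}}\,\Big\|\sum_n x_n\Big\|_p \]
for every increasing sequence $(E_n)$ of conditional expectations and all positive $x_n$ in a non-commutative $L_p$ space, and that the constant cannot be improved. Equivalently, the best constant in the non-commutative Doob maximal inequality is $\cos^{-2}\frac{\pi}{2p}$ for $1<p\le 2$. Together with a theorem of Sukochev and Zhou, this determines the constant for every exponent. We also show that the best constant in the non-commutative Stein inequality is $1/\sin\frac\pi p$ for $1<p<\infty$.
\end{abstract}

\maketitle

{\bf Introduction:}

Since the work of Pisier and Xu \cite{PX}, most of the classical martingale inequalities have found a counterpart in von Neumann algebras. The order of growth of the constants is often known, and it may differ from the classical one. Exact values are much rarer. In this paper we compute them for the inequalities of Doob and Stein.

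Junge \cite{Ju} obtained the non-commutative Doob inequality from its dual version. Let $N$ be a von Neumann algebra with a normal faithful finite trace $\tau$. Let $(N_n)$ be a filtration, that is, an increasing sequence of unital von Neumann subalgebras, and let $(E_n)$ be the trace preserving conditional expectations. Then for $1\le p<\infty$ and positive $x_n\in L_p(N,\tau)$
\begin{equation}\tag{$DD_p$}
 \Big\|\sum_n E_n(x_n)\Big\|_p\le c_p\,\Big\|\sum_n x_n\Big\|_p .
\end{equation}
From now on $c_p$ is the smallest constant which works for all $(N,\tau)$ and all filtrations. For commutative algebras the best constant is $p$, see \cite{Wa}. Junge and Xu \cite{JX} found that $c_p$ is of order $p^2$ as $p\to\infty$, their lower bound coming from the triangular projection. Another proof of the upper bound is given in \cite{JOW}. Sukochev and Zhou \cite{SZ} showed that $c_p=p$ for $1\le p\le2$. This is the range in which $t^{p-1}$ is operator monotone, so that the classical argument survives. For $p>2$ they conjectured that $(DD_p)$ holds with the constant $p^2$. Our main result is the exact value.

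\begin{theorem}\label{main}
Let $2\le p<\infty$. Then
\[ c_p=\frac{1}{\sin^2\frac{\pi}{2p}} . \]
\end{theorem}

Thus $c_3=4$, $c_4=4+2\sqrt2$ and $c_p/p^2\to 4/\pi^2$. Since $c_p\le p^2/2$ for $p\ge2$, the conjecture of \cite{SZ} follows. Since $c_p>p$ for $p>2$, the classical constant fails as soon as operator monotonicity does. By duality we obtain the sharp maximal inequality.

\begin{theorem}\label{doob}{\rm[{\bf Sharp Doob inequality}]}
Let $1<p\le2$ and $x\in L_p(N,\tau)$. Then $E_n(x)=ay_nb$ for all $n$, with contractions $y_n\in N$ and
\[ \|a\|_{2p}\|b\|_{2p}\le\frac{1}{\cos^2\frac{\pi}{2p}}\,\|x\|_p . \]
If $x$ is positive, there is $z\in L_p(N,\tau)$ with $E_n(x)\le z$ for all $n$ and $\|z\|_p\le\cos^{-2}(\frac{\pi}{2p})\|x\|_p$. The constant is best possible in both statements.
\end{theorem}

For $p\ge2$ the best constant is $\frac{p}{p-1}$ by \cite{SZ}. One ingredient of our proof is the sharp form of the Stein inequality of Pisier and Xu,
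\[ \Big\|\Big(\sum_n|E_n(v_n)|^2\Big)^{\frac12}\Big\|_p\le\gamma_p\,\Big\|\Big(\sum_n|v_n|^2\Big)^{\frac12}\Big\|_p . \]
Here $|v|^2=v^*v$, and $\gamma_p$ is again the best constant over all algebras and filtrations. Its order was found in \cite{JX}.

\begin{theorem}\label{stein}
Let $1<p<\infty$. Then $\gamma_p=1/\sin\frac\pi p$.
\end{theorem}

This number is the norm of the Riesz projection on $L_p(\mathbb T)$, by a theorem of Hollenbeck and Verbitsky \cite{HV}. Long \cite{Lo} recently extended their theorem to the triangular projection and to finite subdiagonal algebras; the triangular projection for $p=4$ is treated in \cite{NR}. The triangular projection corresponds to one particular filtration in Theorem \ref{stein}. Our argument is different from those of \cite{HV,Lo} and does not use their results.

The lower bound in Theorem \ref{main} follows by the method of \cite{JX}. The upper bound is proved in three steps. For $2<p<3$ we combine Theorem \ref{stein} with a determinant inequality. For $3<p<4$ we construct a Bellman function which is quadratic in the martingale variable and is built on a special operator monotone function. Finally we pass from $\frac p2$ to $p$ by
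\[ c_p\le 4\cos^2\Big(\frac{\pi}{2p}\Big)\,c_{p/2}\qquad(p>4). \]
Doubling the exponent is a familiar device in this subject, see \cite{PX}. The point here is that nothing is lost. This rests on an operator version of an inequality of Ess\'en \cite{Es} and Verbitsky \cite{Ve}. To prove it we extend to finite von Neumann algebras a part of Hein\"avaara's theory of tracial joint spectral measures \cite{He}, and Long's comparison of these measures with eigenvalues \cite[Section 2]{Lo}.

Section 1 fixes the notation. Theorem \ref{stein} and the lower bound for $c_p$ are proved in section 2, and sections 3, 4 and 5 contain the three steps. In section 6 we deduce Theorem \ref{doob} and show that all constants remain valid for non-tracial states.

\section{\bf Notation and preliminary results}

Traces are normal, faithful and finite, but need not be normalized. The norms are $\|x\|_p=\tau(|x|^p)^{1/p}$, and $\langle x,y\rangle=\tau(y^*x)$. Throughout the paper
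\[ \al=\frac{\pi}{2p} . \]
By density it is enough to test our inequalities on finite sequences of bounded elements. For such a sequence both sides are continuous in $p$. Hence we may omit the exponents $p=2,3,4$ when proving the upper bound in Theorem \ref{main}.

If $S_t$ is a $C^1$ path of selfadjoint elements and $f\in C^1(\rz)$, then $\frac{d}{dt}\tau(f(S_t))=\tau(f'(S_t)\dot S_t)$. For selfadjoint $A,A'\in N$ and a continuous function $F$ of two variables, $F[A,A']$ denotes the operator on $L_2(N)$ obtained by applying $F$ to left multiplication by $A$ and right multiplication by $A'$. We put $F[A]=F[A,A]$. For positive invertible $A_t$ we have
\begin{equation}\label{DK}
 \frac{d}{dt}A_t^{p-1}=J[A_t]\dot A_t,\qquad\text{where}\quad J(a,b)=\frac{a^{p-1}-b^{p-1}}{a-b}.
\end{equation}
By the spectral theorem, for $p>2$, $A\ge0$ and $z=z^*$,
\begin{equation}\label{mean}
 F(a,b)\le\tfrac12(a^{p-2}+b^{p-2})\quad\text{implies}\quad\langle F[A]z,z\rangle\le\tau(A^{p-2}z^2).
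\end{equation}

The Fuglede--Kadison determinant is given by $\log\Delta(x)=\tau(\log|x|)$. We use the following facts from \cite{Br}. The determinant is multiplicative, and $z\mapsto\log\Delta(x+zy)$ is subharmonic or identically $-\infty$. The Brown measure $\mu_x$ is a positive measure of mass $\tau(1)$ on the spectrum of $x$. It satisfies
\[ \log\Delta(x-z)=\int\log|w-z|\,d\mu_x(w),\qquad\tau(f(x))=\int f\,d\mu_x \]
for all $z\in\cz$ and all $f$ holomorphic near the spectrum.

Let $x_1,\dots,x_n\in N$ be positive. We write
\[ a_j=E_j(x_j),\qquad A=\sum_j a_j,\qquad X=\sum_j x_j, \]
and we may assume $A\ne0$. In $M_n(N)$, with its natural trace $\Tr$, we consider
\[ h=\big(a_j^{1/2}a_k^{1/2}\big)_{j,k},\qquad\tilde h=\big(x_j^{1/2}a_k^{1/2}\big)_{j,k}. \]
Each of these matrices is the product of a column and a row. Therefore
\begin{equation}\label{norms}
 \|h\|_p=\|A\|_p,\qquad\|\tilde h\|_p^2\le\|A\|_p\|X\|_p .
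\end{equation}
Let $T$ be the triangular projection, which keeps the entries with $k\le j$. Let $G$ and $\tilde G$ be obtained from $Th$ and $T\tilde h$ by halving the diagonal, and let $d\ge0$ be the diagonal of $G$. Note that $G+G^*=h$.

The diagonals can be made negligible. Indeed, replace every $x_j$ by $l$ copies of $x_j/l$ and repeat $E_j$ accordingly. Then $A$ and $X$ do not change, while the diagonals of $h$ and $\tilde h$ have $L_p$-norm $O(l^{\frac1p-1})$. The symbol $o(1)$ always refers to this refinement with $l\to\infty$. By \eqref{norms}, the upper bound in Theorem \ref{main} follows for a given $p$ once we know that
\begin{equation}\label{goal}
 \|h\|_p\le\frac{1}{\sin\al}\,\|\tilde h\|_p+o(1).
\end{equation}

The first part of the next lemma is the observation behind the lower bounds of \cite{JX}.

\begin{lemma}\label{lift}
Let $2\le p<\infty$. Then
\begin{enumerate}
\item[i)] $\|Tz\|_p\le\gamma_p\|z\|_p$ for all $z\in M_n(N)$;
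\item[ii)] $\|Th\|_p^2\le c_{p/2}\|\tilde h\|_p^2$.
\end{enumerate}
\end{lemma}

\begin{pr}
Let $F_j$ be the conditional expectation of $M_n$ onto $M_j\oplus\cz^{n-j}$. These algebras increase, and $q_j=e_{11}+\dots+e_{jj}$ is central in the $j$-th one. We have $(F_j\otimes id)(e_{jj}z)=e_{jj}zq_j$. Since $\sum_j|e_{jj}z|^2=|z|^2$ and $\sum_j|e_{jj}zq_j|^2=|Tz|^2$, this gives i).

For ii) let $\xi_j=|e_{jj}\tilde h|^2=(a_i^{1/2}x_ja_k^{1/2})_{i,k}$, so that $\sum_j\xi_j=|\tilde h|^2$. As $a_i\in N_j$ for $i\le j$,
\[ (F_j\otimes E_j)(\xi_j)\ge q_j(F_j\otimes E_j)(\xi_j)q_j=\big(a_i^{1/2}a_ja_k^{1/2}\big)_{i,k\le j}=|e_{jj}hq_j|^2 . \]
We sum over $j$ and apply $(DD_{p/2})$ in $M_n(N)$.
\end{pr}

\section{\bf Stein's inequality and the triangular projection}

We need powers of operators on the boundary of the domain of the holomorphic calculus. Let $p>1$ and take the branch of $w^{p-1}$ with $0\le\arg w\le\pi$. For an integer $l>p-1$, the function $w^{p-1}(w+i)^{-l}$ is a uniform limit on the closed upper half-plane of polynomials in $\frac{w-i}{w+i}$. By von Neumann's inequality for the Cayley transform, $S^{p-1}$ is therefore defined for all $S\in N$ with $\Im S\ge0$. It depends continuously on $S$ in norm, and $\|S^{p-1}\|\le C(1+\|S\|)^l$. It agrees with the usual power if $S$ is selfadjoint, and also (consider $S+i\eps$) if the spectrum of $S$ avoids $(-\infty,0]$. The same holds for $\Im S\le0$ with the conjugate branch.

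\begin{prop}\label{upper}
Let $1<p<\infty$, $v_1,\dots,v_n\in N$ and $u_j=E_j(v_j)$. Then
\[ \Big\|\sum_j|u_j|^2\Big\|_p\le\frac1{\sin^2\al}\Big\|\sum_j|v_j|^2\Big\|_p . \]
\end{prop}

\begin{pr}
We assume that not all $u_j$ vanish. For $j-1<t\le j$ put $u_t=u_j$ and $v_t=v_j$. Given $0<\eps\le1$, we define
\[ A_t=\eps+\int_0^t|u_s|^2ds,\qquad Y_t=\eps+\int_t^n|v_s|^2ds, \]
and for $\Re z\ge0$
\[ \Phi(z)=p\int_0^n\tau\Big((u_t+zv_t)\,(A_t+z^2Y_t)^{p-1}\,(u_t^*+zv_t^*)\Big)\,dt . \]
If $\Re z>0$, or if $z$ is close to $0$, the closed numerical range of $A_t+z^2Y_t$ avoids $(-\infty,0]$. So $\Phi$ is holomorphic in the right half-plane and near $0$. By the remarks above it is continuous on the closed half-plane and has polynomial growth. We have
\[ \Phi(0)=p\int_0^n\tau(A_t^{p-1}\dot A_t)\,dt=\tau(A_n^p-\eps^p)>0 . \]
For $j-1<t\le j$ the elements $A_t$ and $u_t$ lie in $N_j$, and hence $\tau(v_tA_t^{p-1}u_t^*)=\tau(u_tA_t^{p-1}u_t^*)$. This shows that
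\begin{equation}\label{der}
 \Phi'(0)=2\Phi(0).
\end{equation}

Now let $z=i\om$ with $\om\in\rz$. Then $S_t=A_t-\om^2Y_t$ is selfadjoint, and $w_\pm=u_t\pm i\om v_t$ satisfy
\[ \tfrac12(|w_+|^2+|w_-|^2)=|u_t|^2+\om^2|v_t|^2=\dot S_t . \]
The integrand in $\Phi(i\om)$ is $\tau(w_+S_t^{p-1}w_-^*)$. By the Cauchy--Schwarz inequality its modulus is at most $\tau(|S_t|^{p-1}\dot S_t)$. With $f(s)=s|s|^{p-1}$ and $S_n\le A_n$ we get
\[ |\Phi(i\om)|\le\tau(f(S_n))-\tau(f(S_0))\le\Phi(0)+R_\eps(\om), \]
where $R_\eps(\om)=\tau\big(f(\eps)-f(\eps-\om^2Y_0)\big)$. Thus for $z>0$ the Poisson inequality gives
\[ \frac1z\log\Big|\frac{\Phi(z)}{\Phi(0)}\Big|\le\frac1\pi\int_\rz\log\Big(1+\frac{R_\eps(\om)}{\Phi(0)}\Big)\frac{d\om}{z^2+\om^2}. \]
By \eqref{der} the left hand side tends to $2$ as $z\to0$. Since $0\le R_\eps(\om)\le C(\om^2+|\om|^{2p})$ uniformly in $\eps$, we may then let $\eps\to0$. With $\rho^2=\|\sum|v_j|^2\|_p/\|\sum|u_j|^2\|_p$, an integration by parts yields
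\[ 1\le\frac1\pi\int_0^\infty\log\big(1+(\rho\om)^{2p}\big)\frac{d\om}{\om^2}
 =\frac{2p\rho}{\pi}\int_0^\infty\frac{\om^{2p-2}}{1+\om^{2p}}\,d\om=\frac{\rho}{\sin\al}. \]
\end{pr}

\begin{pr}[Proof of Theorem \ref{stein}]
The map $(v_n)\mapsto(E_n(v_n))$ is a selfadjoint projection on the column spaces. Hence $\gamma_2=1$ and $\gamma_p=\gamma_{p'}$ for $p'=\frac p{p-1}$, and we may assume $p>2$. Proposition \ref{upper} for the exponent $\frac p2$ gives $\gamma_p\le1/\sin\frac\pi p$.

The converse is known, see \cite{GK,JX,NR}, and we recall the argument. The $n\times n$ Toeplitz matrix of a trigonometric polynomial $f$ differs from a circulant by a matrix of bounded rank and norm. So its Schatten $p$-norm is asymptotic to $n^{1/p}\|f\|_p$. By Lemma \ref{lift} i), the Riesz projection $P_+$ has norm at most $\gamma_p$ on $L_p(\mathbb T)$. Let $g(z)=(\frac{1+z}{1-z})^\beta$ with $0<\beta<\frac1p$, and $f=g-\cos(\pi\beta)\bar g$. Then $|f|=\sin(\pi\beta)|g|$ on $\mathbb T$ and $P_+f=g-\cos(\pi\beta)$. Since $\|g\|_p\to\infty$ as $\beta\to\frac1p$, we obtain $\gamma_p\ge1/\sin\frac\pi p$.
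\end{pr}

\begin{pr}[Proof of the lower bound in Theorem \ref{main}]
Kadison's inequality $|E_n(v)|^2\le E_n(|v|^2)$ gives $c_p\ge\gamma_{2p}^2=\sin^{-2}\al$.
\end{pr}

\section{\bf The sharp dual inequality for \boldmath$2\le p\le3$\unboldmath}

In this section $2<p<3$. By scaling and analytic continuation there is a constant $C_p>0$ such that
\begin{equation}\label{mellin}
 \int_0^\infty\Big(\log(1+s\la)-s\la+\frac{s^2\la^2}2\Big)\frac{ds}{s^{p+1}}=C_p\la^p\qquad(\Re\la\ge0).
\end{equation}

\begin{lemma}\label{cheb}
There is $\kappa>0$ such that for all real $x,y\ge0$
\[ \int_0^\infty\Big(\log(1+sx+s^2y^2)-sx+\frac{s^2}2(x^2-2y^2)\Big)\frac{ds}{s^{p+1}}\ge\kappa\,\big(x^p-(2y\cos\al)^p\big). \]
\end{lemma}

\begin{pr}
By homogeneity and continuity we may take $y=1$ and $x=2t>0$. We factor $1+2st+s^2=(1+s\la_1)(1+s\la_2)$. By \eqref{mellin} the integral equals $C_p(\la_1^p+\la_2^p)=2C_pP(t)$, where $P(\cos\vartheta)=\cos p\vartheta$ for $0\le\vartheta<\frac\pi2$ and $P(\cosh\vartheta)=\cosh p\vartheta$. The derivative of $P$ with respect to $t^p$ is
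\[ \frac{\Im(1+i\xi)^p}{\xi}\quad(t<1,\ \xi=\tan\vartheta),\qquad
 \frac{(1+\xi)^p-(1-\xi)^p}{2\xi}\quad(t>1,\ \xi=\tanh\vartheta). \]
Both numerators vanish at $\xi=0$, and both quotients tend to $p$ there. The first numerator is concave in $\xi\ge0$ because $\Im(1+i\xi)^{p-2}\ge0$, and the second is convex. So the derivative increases with $t$, and $P$ is a convex function of $t^p$. At $t=\cos\al$ it vanishes and has positive slope. The assertion says that it lies above its tangent at this point.
\end{pr}

\begin{prop}\label{det}
We have $\|h\|_p\le2\cos\al\,\|\tilde G\|_p+o(1)$.
\end{prop}

\begin{pr}
Let $\A$ be the algebra of lower triangular matrices whose $j$-th row has entries in $N_j$ for every $j$. It contains $G$. For $L\in\A$ we have $(GL)_{jk}=a_j^{1/2}w_{jk}$ and $(\tilde GL)_{jk}=x_j^{1/2}w_{jk}$ with the same element
\[ w_{jk}=\sum_{i<j}a_i^{1/2}L_{ik}+\tfrac12a_j^{1/2}L_{jk}\in N_j . \]
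Since $E_j(x_j)=a_j$, it follows that
\begin{equation}\label{iso}
 \|\tilde GL\|_2=\|GL\|_2\qquad(L\in\A).
\end{equation}

Let $s>0$. Then $1+sG=(1+sd)(1+z)$ with a nilpotent $z\in\A$. Hence $L=(1+sG)^{-1}$ belongs to $\A$ and $\Delta(1+sG)=\Delta(1+sd)$. As $|1+sG|^2=1+sh+s^2|G|^2$, we have
\[ R:=L^*(1+sh+s^2|\tilde G|^2)L=1+s^2\big(|\tilde GL|^2-|GL|^2\big). \]
By \eqref{iso}, $\Tr\log R\le\Tr(R-1)=0$. This means that
\[ \Tr\log(1+sh+s^2|\tilde G|^2)\le2\Tr\log(1+sd). \]
Let $x(t)$ and $y(t)$, $0<t<\Tr(1)$, be the singular value functions of $h$ and $\tilde G$. The singular value function of $sh+s^2|\tilde G|^2$ is submajorized by $sx+s^2y^2$, see \cite[Theorem 4.4]{FK}, and the two functions have the same integral. By concavity of the logarithm,
\[ \int\log(1+sx+s^2y^2)\,dt\le2\Tr\log(1+sd). \]
Moreover $\int x\,dt=2\Tr(d)$, and \eqref{iso} with $L=1$ gives
\[ \int(x^2-2y^2)\,dt=\Tr(h^2-2G^*G)=2\Re\Tr(G^2)=2\Tr(d^2). \]
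We combine these three relations and integrate against $s^{-p-1}ds$. Fubini's theorem applies, because the brackets in \eqref{mellin} and Lemma \ref{cheb} are $O(\min\{s^2,s^3\})$ for bounded $\la,x,y$. The result is
\[ \kappa\,\big(\|h\|_p^p-(2\cos\al)^p\|\tilde G\|_p^p\big)\le2C_p\|d\|_p^p=o(1). \]
\end{pr}

\begin{pr}[Proof of Theorem \ref{main} in the case $2\le p\le3$]
Lemma \ref{lift} i) and Theorem \ref{stein} give $\|\tilde G\|_p\le\|\tilde h\|_p/\sin2\al+o(1)$. Together with Proposition \ref{det} this is \eqref{goal}.
\end{pr}

\section{\bf The sharp dual inequality for \boldmath$3\le p\le4$\unboldmath}

In this section $3<p<4$, and we use the constants
\[ \theta=\frac p2-1,\qquad t_0=\sin^2\al,\qquad\la=\cos^2\al,\qquad c=\frac p{2\pi}\tan\al . \]
We first construct an operator monotone function $k$ and a measure $m$ which satisfy the functional equation \eqref{fe} below. This equation will allow us to complete a square in Proposition \ref{bell}. For a bounded smooth function $F$ on $(0,\infty)$ we put $\check F(a)=F(1/a)$ and
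\[ \HH F(a)=\pv\int_0^\infty\frac{F(b)}{a-b}\,\frac{db}{\sqrt b}. \]
Then $\HH1=0$, and the substitution $b\mapsto1/b$ gives
\begin{equation}\label{flip}
 \HH F(1/a)=-a\,\HH\check F(a).
\end{equation}
We also use Euler's integral
\begin{equation}\label{euler}
 \pv\int_0^\infty\frac{b^{\beta-1}}{1-b^p}\,db=\frac\pi p\cot\frac{\pi\beta}p\qquad(0<\beta<p).
\end{equation}
Now we define
\[ g(a)=\frac{a-1}{a^p-1},\qquad e(a)=p\,\frac{t_0+\la a^{p/2}}{a^p-1}-\frac1{a-1},\qquad k=\frac{\HH e}{\pi^2g}. \]
The singularities at $a=1$ are removable, so these functions are real analytic on $(0,\infty)$. The function $e$ is bounded and $O(1/a)$ at infinity, and $e+\check e=1-pt_0$ is constant.

\begin{lemma}\label{k}
The function $k$ has the following properties.
\begin{enumerate}
\item[i)] $k(a)=a^{p-2}k(1/a)$ and $\HH(kg)(a)=e(1/a)/a$.
\item[ii)] There is a continuous function $w$ with $0<w(s)\le C\min\{s,s^{p-3}\}$ such that
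\[ k(a)=\int_0^\infty\frac a{a+s}\,w(s)\,\frac{ds}s . \]
\item[iii)] $k(a)\le\frac12k(1)(1+a^{p-2})$ and $k(1)t_0<c\la$.
\end{enumerate}
\end{lemma}

\begin{pr}
i) Let $K=kg$. Then $\pi^2K=\HH e=-\HH\check e$, and \eqref{flip} gives $K(1/a)=aK(a)$. Since $g(1/a)=a^{p-1}g(a)$, the symmetry of $k$ follows. Let $H\phi(\xi)=\pv\int_\rz\frac{\phi(\eta)}{\xi-\eta}d\eta$, so that $H^2=-\pi^2$ on $L_2(\rz)$. The odd function $\phi(\eta)=\check e(\eta^2)/\eta$ lies in $L_2(\rz)$, and $H\phi(\xi)=\HH\check e(\xi^2)=-\pi^2K(\xi^2)$. On the other hand, $H$ maps the even function $K(\eta^2)$ to $\xi\,\HH K(\xi^2)$. Therefore $\xi\,\HH K(\xi^2)=\phi(\xi)$, which is the second identity.

ii) By \eqref{euler},
\[ \int_0^\infty e(b)\frac{db}{\sqrt b}=\pi(\la\tan\al-t_0\cot\al)=0 . \]
We have $(b-1)e(b)=pf(b)-1$ with the positive function $f(b)=(t_0+\la b^{p/2})g(b)$. Writing $a-1=(a-b)+(b-1)$, we get $(a-1)\HH e(a)=p\HH f(a)$. By Plemelj's formula, $k$ continues analytically to the upper half-plane by
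\[ \frac{\pi^2}{p}\,k(a)=\frac{a^p-1}{(a-1)^2}\,I(a)+i\pi\,\frac{t_0+\la a^{p/2}}{\sqrt a\,(a-1)},\qquad I(a)=\int_0^\infty\frac{f(b)}{a-b}\frac{db}{\sqrt b}, \]
and to $\cz\setminus(-\infty,0]$ by reflection. For $\Im a>0$ the path of integration in $I$ may be turned to the ray $\arg b=-\frac\pi p$. On this ray $f(b)/\sqrt b$ is integrable, because $p>3$. Hence $I(a)=O(1/|a|)$ and $k(a)=O(|a|^{p-3})$ at infinity. By the symmetry in i), $k(a)=O(|a|)$ at $0$. For $s>0$ we find
\[ \frac{\pi^2}p\Im k(-s+i0)=\frac{s^p\sin(\pi p)\,I(-s)}{(1+s)^2}-\pi\la\,\frac{s^{\frac{p-1}2}\sin\frac{\pi p}2}{1+s}. \]
This is positive, since $I(-s)$, $\sin(\pi p)$ and $\sin\frac{\pi p}2$ are all negative. Cauchy's formula for $k(a)/a$ on a keyhole contour now gives ii) with $w(s)=\frac1\pi\Im k(-s+i0)$.

iii) By ii), $k$ is positive and concave with $k(0)=0$. By i), $k'(1)=\theta k(1)$. As $a^{p-2}$ is convex,
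\[ k(a)\le k(1)\big(1+\theta(a-1)\big)\le\tfrac12k(1)(1+a^{p-2}). \]
The function $K$ is bounded and Lipschitz with $K(0)=0$. So we may let $a\to0$ in
\[ \int_0^\infty\frac{K(b)-K(a)}{b-a}\frac{db}{\sqrt b}=-\frac{e(1/a)}a \]
and obtain $\int_0^\infty K(b)b^{-3/2}db=1$. On $[0,1]$ we have $K(b)\ge k(1)b(1-b)$, whence $k(1)\le\frac34$. Finally $c\la/t_0=\frac p{2\pi}\cot\al>\frac{3\sqrt3}{2\pi}>\frac34$.
\end{pr}

Let $m$ be the finite positive measure $\delta_1+c\,g(b)b^{-1/2}db$ on $(0,\infty)$, and
\[ \si(a)=\int\frac{k(a)-k(b)}{a-b}\,dm(b)=\int\!\!\int_0^\infty\frac{w(s)\,ds}{(a+s)(b+s)}\,dm(b). \]

\begin{lemma}\label{sigma}
We have $\int\si\,dm=\frac p2k(1)$ and
\begin{equation}\label{fe}
 \si(a)+a^{p-2}\si(1/a)=(k(1)+c)\,\frac{a^{p-1}-1}{a-1}-cp\la\,a^\theta .
\end{equation}
\end{lemma}

\begin{pr}
From \eqref{euler} we get
\begin{equation}\label{two}
 c\int_0^\infty\frac{b^{p-1}-1}{b^p-1}\frac{db}{\sqrt b}=1,\qquad c\int_0^\infty b^\theta g(b)\frac{db}{\sqrt b}=\tan^2\al .
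\end{equation}
Since $\check g(b)=b^{p-1}g(b)$, we have
\[ g(b)-a\check g(b)=1-a+(a-b)\,\frac{b^{p-1}-1}{b^p-1}. \]
Together with \eqref{flip} and \eqref{two} this shows that $c\,\HH g(a)+c\,\HH g(1/a)=1$. Consequently $r(a)=\frac1{a-1}+c\,\HH g(a)$ satisfies $r(a)+r(1/a)=0$ for $a\ne1$. By Lemma \ref{k} i),
\[ \si(a)=k(a)r(a)-\frac{k(1)}{a-1}-c\,\frac{e(1/a)}a . \]
By the symmetry of $k$, the first term does not contribute to the left hand side of \eqref{fe}. The second contributes $k(1)\frac{a^{p-1}-1}{a-1}$. For the third we compute from the definition of $e$ that
\[ \frac{e(1/a)}a+a^{p-1}e(a)=p\la\,a^\theta-\frac{a^{p-1}-1}{a-1}. \]
This proves \eqref{fe}. Finally, $\int F\,dm=\int b^{p-2}F(1/b)\,dm(b)$ for every $F\ge0$. By \eqref{two}, $\int\frac{b^{p-1}-1}{b-1}dm=p$ and $\int b^\theta dm=1/\la$. Integrating \eqref{fe} thus gives $2\int\si\,dm=(k(1)+c)p-cp$.
\end{pr}

Let $\mathbf k(a,b)=b^{p-2}k(a/b)$. By Lemma \ref{k} this function is symmetric and extends continuously to $[0,\infty)^2$, with value $0$ on the axes.

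\begin{prop}\label{bell}
Let $(A_t)_{0\le t\le n}$ be a piecewise linear increasing path in $N$ from $A_0=0$ to $A_n=A$, and let $B=\int_0^nA_t^\theta\dot A_tA_t^\theta\,dt$. Then for every selfadjoint $M\in N$
\[ \tfrac12\big\langle\mathbf k[A](M-\la A),M-\la A\big\rangle\ge c\la\,\big(\tau(A^{p-1}M)-p\la\,\tau(BM)\big). \]
\end{prop}

\begin{pr}
We first compute along a path of invertible elements. For $s,b>0$ put
\[ w_s(b)=b^{p-2}w(s/b),\qquad n_s(b)=\int\frac{b}{bb'+s}\,dm(b'). \]
The substitution $s\mapsto bs$ and Lemmas \ref{k} and \ref{sigma} give $\mathbf k(a,b)=\int_0^\infty\frac a{a+s}w_s(b)\frac{ds}s$ and
\begin{equation}\label{sub}
 \int_0^\infty\frac{w_s(b)n_s(b)}{a+s}\,ds=b^{p-2}\si\Big(\frac ab\Big),\qquad
 \int_0^\infty w_s(b)n_s(b)^2ds=\frac p2k(1)b^{p-1}.
\end{equation}
Let $R_s=(A_t+s)^{-1}$. The function
\[ Q(t,t')=\langle\mathbf k[A_t,A_{t'}]M,M\rangle=\int_0^\infty\tau\big(M(1-sR_s)Mw_s(A_{t'})\big)\frac{ds}s \]
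has the partial derivative $\partial_tQ=\int_0^\infty\tau(\dot A_tR_sMw_s(A_{t'})MR_s)\,ds$. This integral converges uniformly because $p<4$, so $\partial_tQ$ is jointly continuous on each linear piece. Since $\mathbf k$ is symmetric, so is $Q$. Hence
\[ \frac12\frac d{dt}Q(t,t)=\int_0^\infty\tau\big(\dot A_tR_sMw_s(A_t)MR_s\big)\,ds . \]

Now let $Z_s=MR_s-\la n_s(A_t)$. Since $\dot A_t\ge0$ and $w\ge0$,
\[ \int_0^\infty\tau\big(\dot A_t\,Z_s^*w_s(A_t)Z_s\big)\,ds\ge0 . \]
We expand this expression. By \eqref{sub} and \eqref{fe}, the two mixed terms add up to $-\la\langle F[A_t]\dot A_t,M\rangle$, where
\[ F(a,b)=b^{p-2}\si(a/b)+a^{p-2}\si(b/a)=(k(1)+c)J(a,b)-cp\la(ab)^\theta . \]
With \eqref{DK} and the second formula in \eqref{sub} we arrive at
\[ \frac d{dt}\Big(\frac12Q(t,t)-\la(k(1)+c)\tau(A_t^{p-1}M)+\frac{\la^2}2k(1)\tau(A_t^p)\Big)
 +cp\la^2\tau(A_t^\theta\dot A_tA_t^\theta M)\ge0 . \]
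We apply this to the path $A_t+\eps$, integrate over $[0,n]$ and let $\eps\to0$. The terms at $t=0$ tend to $0$. Since $\mathbf k[A]A=k(1)A^{p-1}$, what remains is the assertion.
\end{pr}

\begin{pr}[Proof of Theorem \ref{main} in the case $3\le p\le4$]
We normalize $\|A\|_p=1$ and take $M=A-X$. Let $A_0=0$ and $\dot A_t=a_j$ for $j-1<t<j$. For these $t$,
\[ E_j(M)=\sum_{i<j}\big(a_i-E_j(x_i)\big)\le A_t, \]
and $A_t^\theta\dot A_tA_t^\theta$ is a positive element of $N_j$. Therefore
\[ \tau(BM)\le\int_0^n\tau(A_t^{p-1}\dot A_t)\,dt=\frac1p . \]
Put $Z=\la A-M=X-t_0A$. Proposition \ref{bell}, Lemma \ref{k} iii) and \eqref{mean} give
\begin{align*}
 0&\le\frac{k(1)}2\tau(A^{p-2}Z^2)+c\la\,\tau(A^{p-1}Z)\\
  &=\frac{k(1)}2\tau(A^{p-2}X^2)+\big(c\la-k(1)t_0\big)\tau(A^{p-1}X)+\frac{k(1)}2t_0^2-c\la t_0 .
\end{align*}
The coefficient $c\la-k(1)t_0$ is positive by Lemma \ref{k} iii). So H\"older's inequality applies to both traces, and we obtain
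\[ 0\le\big(\|X\|_p-t_0\big)\Big(\frac{k(1)}2\big(\|X\|_p-t_0\big)+c\la\Big). \]
The second factor is positive, and hence $\|X\|_p\ge t_0=\sin^2\al$.
\end{pr}

\section{\bf The sharp dual inequality for \boldmath$4<p<\infty$\unboldmath}

Ess\'en \cite{Es} and Verbitsky \cite{Ve} proved that $\|\Re f\|_p\le\cos\al\,\|f\|_p$ for $p\ge2$ and analytic functions $f$ with $f(0)=0$. We need the same estimate for the triangular matrix $G$, whose real part is positive.

Let $x,y$ be selfadjoint elements of a finite von Neumann algebra with $x\ge\eps>0$, and let $R=[\eps,\|x\|]\times[-\|y\|,\|y\|]$. We denote the coordinates of $\rz^2$ by $(a,b)$. The function $\tau(e^{i(\xi x+\eta y)})$ is entire in $(\xi,\eta)$ and bounded by $\tau(1)\sup_R|e^{i(\xi a+\eta b)}|$. By the Paley--Wiener--Schwartz theorem there is a real distribution $W$, supported in $R$, such that
\begin{equation}\label{weyl}
 W\big(F(\xi a+\eta b)\big)=\tau\big(F(\xi x+\eta y)\big)
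\end{equation}
for $F(w)=e^{iw}$. This is the trace of the Weyl calculus \cite{An}. By differentiation, \eqref{weyl} holds for polynomials $F$. By approximation it holds for smooth $F$ if $\xi,\eta$ are real. If $\xi,\eta$ are complex, it holds for $F$ holomorphic near the convex set $\{\xi a+\eta b:(a,b)\in R\}$, which contains the spectrum of $\xi x+\eta y$.

For matrices the next lemma follows from Hein\"avaara's theorem \cite{He}, and it is closely related to Stahl's theorem \cite{St}. We give a proof which works in every finite von Neumann algebra.

\begin{lemma}\label{pos}
Let $p>1$. There is a positive, compactly supported measure $\nu$ on $\rz$ such that $W(a^pF(b/a))=\int F\,d\nu$ for all smooth $F$.
\end{lemma}

\begin{pr}
The formula defines a compactly supported distribution $\nu$. It suffices to show that its Poisson integral is non-negative. So we fix $\zeta$ with $\Im\zeta>0$, put $D=b-\zeta a$, and have to prove
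\begin{equation}\label{poisson}
 W\big(a^{p+1}\Im D^{-1}\big)\ge0 .
\end{equation}
For real $r,s$, the operator $y-\zeta x+s(x-r)$ has imaginary part at most $-\eps\Im\zeta$. Thus \eqref{weyl} applies to a branch of the logarithm on the lower half-plane:
\[ \tau\big(\log(y-\zeta x+s(x-r))\big)=W\big(\log(D+s(a-r))\big). \]
Let $\mu_r$ be the Brown measure of $(x-r)(y-\zeta x)^{-1}$. Differentiating at $s=0$ gives
\begin{equation}\label{lin}
 \int\Im z\,d\mu_r(z)=W\big((a-r)\Im D^{-1}\big).
\end{equation}
Taking real parts at $s$, $-s$ and $0$, and using that $\Delta$ is multiplicative, gives
\[ \int\log|1-s^2z^2|\,d\mu_r(z)=W\big(\log|1-s^2(a-r)^2D^{-2}|\big). \]
We integrate this against $\chi(r)\,dr$ with $0\le\chi\in C_c^\infty(\rz)$, and then against $s^{-2}ds$ over $(0,\infty)$. After the first integration the test function is
\[ \int\chi(a-r)\log|1-s^2r^2D^{-2}|\,dr . \]
Near $R$, $\Im D$ stays away from $0$. So each derivative of this function in $(a,b)$ is $O(s^2)$ as $s\to0$ and $O(\log s)$ as $s\to\infty$, and the second integration also commutes with $W$. Since $\int_0^\infty\log|1-s^2z^2|\,s^{-2}ds=\pi|\Im z|$ and $\Im D^{-1}>0$, we obtain
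\[ \int\chi(r)\int|\Im z|\,d\mu_r(z)\,dr=W\Big(\Im D^{-1}\int\chi(r)|a-r|\,dr\Big). \]
Adding \eqref{lin}, integrated against $\chi$, we see that $W(\phi(a)\Im D^{-1})\ge0$ for $\phi(a)=\int\chi(r)(a-r)_+dr$. The function $a^{p+1}=p(p+1)\int_0^\infty r^{p-1}(a-r)_+dr$ is a limit of such functions in $C^\infty(0,\infty)$. This proves \eqref{poisson}.
\end{pr}

For matrices, the following comparison and its proof by Jensen's formula are found in \cite[Section 2]{Lo}.

\begin{lemma}\label{jensen}
Let $\psi$ be smooth and subharmonic in the right half-plane. Then $W(\psi(a+ib))\ge\int\psi\,d\mu_{x+iy}$.
\end{lemma}

\begin{pr}
Let $S=x+iy$. On a convex neighbourhood of $R$ we can write
\[ \psi(w)=\Re F(w)+\int\chi(z)\log|w-z|\,dz, \]
where $F$ is holomorphic, $0\le\chi\in C_c^\infty(\cz)$ and $dz$ is area measure. For $\Re F$ there is equality by \eqref{weyl}. Now $\log|w|$ is the mean of $\log|2\Re(e^{i\vartheta}w)|$ over $\vartheta$. So the second term is a mean of functions of the single real variable $\Re(e^{i\vartheta}w)$, and these are jointly smooth in $\vartheta$ and $w$. By \eqref{weyl}, the value of $W$ on this term is
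\[ \int\chi(z)\int_0^{2\pi}\log\Delta\big((S-z)+e^{-2i\vartheta}(S-z)^*\big)\,\frac{d\vartheta}{2\pi}\,dz . \]
By subharmonicity the inner integral is at least $\log\Delta(S-z)=\int\log|w-z|\,d\mu_S(w)$.
\end{pr}

The proof of the next proposition passes through a weighted $L_2$ estimate. An estimate of the same shape, for exponents between $1$ and $2$ and with a general weight, is \cite[Theorem 1.2]{Lo}.

\begin{prop}\label{essen}
Let $3<p<\infty$. Then $\|h\|_p\le2\cos\al\,\|G\|_p+o(1)$.
\end{prop}

\begin{pr}
Let $\psi(z)=-\Re z^p$ for $|\arg z|\le3\al$, and $\psi(z)=0$ elsewhere. Near the rays $\arg z=\pm3\al$ we have $\psi=\max\{-\Re z^p,0\}$, so $\psi$ is subharmonic on $\cz\setminus\{0\}$. We claim that for some $\kappa>0$
\begin{equation}\label{tan}
 \psi(1+i\xi)\le\kappa\,(\xi^2-\tan^2\al)\qquad(\xi\in\rz).
\end{equation}
Let $\xi=\tan\vartheta\ge0$, and note that $\al<\frac\pi{p-1}<3\al<\frac\pi2$. For $\vartheta<3\al$ the derivative of $\psi(1+i\xi)$ with respect to $\xi^2$ is $\frac p{2\xi}\Im(1+i\xi)^{p-1}$. For $\vartheta<\frac\pi{p-1}$ it is positive, and it is decreasing because $\Im(1+i\xi)^{p-1}$ is concave there. In this range \eqref{tan} is the tangent inequality at the zero $\vartheta=\al$, and this determines $\kappa$. For $\frac\pi{p-1}\le\vartheta\le3\al$ the left hand side of \eqref{tan} decreases, and afterwards it vanishes. This proves the claim.

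We apply the two lemmas in $M_n(N)$ to $x+iy=G+\eps$, so that $x=\frac h2+\eps$. Averaging $\psi$ over small rotations gives smooth, subharmonic, $p$-homogeneous functions on $\cz\setminus\{0\}$ which converge locally uniformly to $\psi$. The spectrum of $G+\eps$ lies in $(0,\infty)$, and $(G+\eps)^p$ has the diagonal $(d+\eps)^p$. Hence Lemmas \ref{pos} and \ref{jensen} yield
\[ \int\psi(1+i\xi)\,d\nu(\xi)\ge\int\psi\,d\mu_{G+\eps}=-\|d+\eps\|_p^p . \]
Since $\nu$ is positive, \eqref{tan} implies
\[ \int(1+\xi^2)\,d\nu\ge\frac{\nu(\rz)}{\cos^2\al}-\frac1\kappa\|d+\eps\|_p^p . \]

For small real $t$ we have $\int(1+t\xi)^pd\nu=\Tr((x+ty)^p)$ by \eqref{weyl}. Thus $\nu(\rz)=\|x\|_p^p$. Differentiating twice and using \eqref{DK}, we get
\[ \int\xi^2d\nu=\frac1{p-1}\langle J[x]y,y\rangle\le\Tr(x^{p-2}y^2). \]
The last step is \eqref{mean}, which applies because $a^{p-2}$ is convex. As $\Tr(x^{p-2}(xy-yx))=0$, it follows that
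\[ \frac{\|x\|_p^p}{\cos^2\al}-\frac1\kappa\|d+\eps\|_p^p\le\Tr\big(x^{p-2}|G+\eps|^2\big)\le\|x\|_p^{p-2}\|G+\eps\|_p^2 . \]
We let $\eps\to0$ and recall that $\|d\|_p=o(1)$, while $\|h\|_p=\|A\|_p$ is fixed.
\end{pr}

\begin{pr}[Proof of Theorem \ref{main} in the case $4<p<\infty$]
The theorem is proved on $[2,4]$. By induction over the intervals $(2^j,2^{j+1}]$ we may therefore assume that $c_{p/2}=\sin^{-2}2\al$. Then Lemma \ref{lift} ii) gives $\|G\|_p\le\|\tilde h\|_p/\sin2\al+o(1)$. Together with Proposition \ref{essen} this is \eqref{goal}.
\end{pr}

\section{\bf Applications}

Junge's theorem holds for arbitrary normal faithful states, and so do the sharp estimates.

\begin{cor}\label{state}
Let $\varphi$ be a normal faithful state on a von Neumann algebra $N$, and let $(E_n)$ be $\varphi$-preserving conditional expectations onto an increasing sequence of von Neumann subalgebras. In the Haagerup spaces $L_p(N)$, the inequality $(DD_p)$ holds with constant $\sin^{-2}\frac\pi{2p}$ for $2\le p<\infty$, and Stein's inequality holds with constant $1/\sin\frac\pi p$ for $1<p<\infty$.
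\end{cor}

\begin{pr}
We use Haagerup's reduction in the following form, see \cite[Sections 2--4 and 7.2]{HJX}. The state and the filtration extend to a von Neumann algebra $\mathcal R\supset N$, with $L_p(N)\subset L_p(\mathcal R)$ isometrically. There are subalgebras $\mathcal R_l\subset\mathcal R$ with state preserving conditional expectations $\Phi_l$, which commute with all $E_n$ and converge strongly to the identity on $L_p(\mathcal R)$. Each $\mathcal R_l$ carries a normal faithful finite trace preserved by all $E_n$. The identification of $L_p(\mathcal R_l)$ with the tracial $L_p$ space respects products, adjoints and the $E_n$. We apply Theorems \ref{main} and \ref{stein} to the finite sequence $(\Phi_l(x_j))_j$ and let $l\to\infty$.
\end{pr}

\begin{pr}[Proof of Theorem \ref{doob}]
Let $p'=\frac p{p-1}\ge2$. Junge's duality theorem \cite[Proposition 3.6, Remark 3.7, Lemma 3.9]{Ju} says that both statements hold with any constant which is valid in $(DD_{p'})$. By Theorem \ref{main}, $c_{p'}=\sin^{-2}\frac\pi{2p'}=\cos^{-2}\frac\pi{2p}$.

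Conversely, suppose that the second statement holds with a constant $C$. For positive $x\in L_p$ and positive $x_n\in L_{p'}$ we then have
\[ \tau\Big(x\sum_nE_n(x_n)\Big)=\sum_n\tau(E_n(x)x_n)\le\tau\Big(z\sum_nx_n\Big)\le C\|x\|_p\Big\|\sum_nx_n\Big\|_{p'}, \]
and so $C\ge c_{p'}$. The first statement implies the second with the same constant: normalize $\|a\|_{2p}=\|b\|_{2p}$ and take $z=\frac12(aa^*+b^*b)$.
\end{pr}

The duality theorem of \cite{Ju} is proved for Haagerup spaces. Hence Theorem \ref{doob} also holds in the setting of Corollary \ref{state}. We finish with the sharp form of \cite[Corollary 5.1]{Ju} for $p\le2$.

\begin{cor}
Let $1<p\le2$ and let $(z_n)$ be a positive submartingale which is bounded in $L_p(N)$. Then there is $z\in L_p(N)$ with $z_n\le z$ for all $n$ and
\[ \|z\|_p\le\frac1{\cos^2\frac\pi{2p}}\,\sup_n\|z_n\|_p . \]
The constant is best possible.
\end{cor}

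\begin{pr}
Let $x$ be a weak cluster point of $(z_n)$. It is positive, and $\|x\|_p\le\sup_n\|z_n\|_p$. Since $z_n\le E_n(z_l)$ for $l\ge n$, we have $z_n\le E_n(x)$, and Theorem \ref{doob} applies. The constant is already optimal for martingales.
\end{pr}

\noindent 2020 Mathematics Subject Classification: 46L53, 46L52, 60G42.\newline
Key-words: Non-commutative martingales, Doob's inequality, Stein's inequality, best constants

\end{document}
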